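\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bs}{\boldsymbol{s}}
\newcommand{\Lip}{\textup{Lip}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Quantitative weak mixing of irrational polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a log-H\"older bound, uniform in the spectral parameter, for the spectral measures of the billiard flow in any polygon with a Diophantine angle. This gives logarithmic rates of ergodicity and weak mixing for almost every polygon, and for every irrational polygon with algebraic vertices. The proof resembles the multiscale analysis of twisted Birkhoff integrals used by Marshall-Maldonado for self-affine tilings. We also show that in a right triangle the velocity spreads at most logarithmically in time. Hence no right triangle has a polynomial rate, and a right triangle has a logarithmic rate if and only if it is Diophantine.
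\end{abstract}

\maketitle

\section{Introduction}

Two point masses on a segment, colliding elastically with each other and with the endpoints, form one of the simplest models of a gas. After a linear change of coordinates they become a single billiard ball in a right triangle, with an acute angle $\alpha$ such that $\tan^2\alpha$ is the ratio of the masses. When $\alpha/\pi$ is irrational, infinitely many velocities are available, and one may ask how long the system takes to reach equilibrium. Simulations show a relaxation so slow that it has been interpreted as a failure of ergodicity \cite{WCP,HZ}.

The same question makes sense in any polygon. A polygon is \textit{rational} if all its angles lie in $\pi\mathbb{Q}$, and \textit{irrational} otherwise. A rational billiard splits into flows on compact translation surfaces, and renormalization on moduli space gives precise rates for these (see the survey \cite{F23}). An irrational billiard has no such reduction. As far as we know, no explicit rate of ergodicity or weak mixing, valid at all large times, was available for any irrational polygon.

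The earlier results closest to ours are the following.
\begin{itemize}
\item In \cite{KMS} S. Kerckhoff, H.~Masur and J.~Smillie obtained a dense $G_\delta$ set of ergodic polygons. Ya.~Vorobets \cite{Vo} gave explicit examples, whose angles are extremely well approximated by rational multiples of $\pi$.
\item In \cite{CF} J.~Chaika and G.~Forni obtained a dense $G_\delta$ set of weakly mixing polygons. With F.~Arana-Herrera \cite{ACF}, they determined the rational polygons that are weakly mixing in almost every direction.
\item In \cite{AF} J.~Athreya and G.~Forni proved power bounds for ergodic averages in almost every direction of a rational polygon. Polynomial weak mixing of typical translation flows is due to A.~Bufetov and B.~Solomyak \cite{BS21} and to G.~Forni \cite{F22}.
\item A recent preprint of OpenAI \cite{OAI} proves that every irrational triangle is weakly mixing. This is a qualitative statement.
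\item In \cite{MM} J.~Marshall-Maldonado, extending work of Bufetov and Solomyak \cite{BS14}, proved uniform log-H\"older spectral bounds and logarithmic weak mixing for a class of non-Pisot self-affine tilings.
\end{itemize}

Our purpose is to obtain rates for irrational billiards. Suppose that the polygon is \textit{Diophantine} (Definition \ref{def:dioph}), as are almost all polygons and all irrational polygons with algebraic vertices. Theorem \ref{thm:main} bounds its spectral measures uniformly on $\R$. Theorem \ref{thm:corr} deduces that, for $f$ Lipschitz with zero mean and $g\in L^2$,
\[
\frac1T\int_0^T|\langle f\circ\phi_t,g\rangle|^2\,dt\le C\norm{f}_{\Lip}^2\norm{g}_2^2\,(\log T)^{-\gamma},\qquad T\geq2,
\]
with an explicit $\gamma>0$. If $f$ is a trigonometric polynomial in the direction, one can take $\gamma=1/14$ in every irrational polygon.

Neither the logarithm nor the arithmetic hypothesis can be removed. Theorem \ref{thm:slow} shows that in a right triangle the direction at time $T$ is, with high probability, one of $O(\log T)$ values determined by the initial direction. This proves a form of the slow spreading observed in \cite{WCP,HZ}. It follows (Theorem \ref{thm:sharp}) that for right triangles the inequality above fails for all $\gamma>2$, and holds for some $\gamma>0$ exactly in the Diophantine case. We do not determine the best exponent. Nor do we address mixing, or the power decay that simulations suggest for other triangles \cite{CP}.

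The plan of the upper bound resembles that of \cite{MM,BS14}. There, twisted integrals of an $\R^d$-action are compared across many scales, an arithmetic lower bound keeps the phases of return vectors away from zero, and different ranges of the spectral parameter are patched together. Here the action is a partially defined action of $\R^2$, the scales are rectangles of equal area, and loops around the vertices play the role of return vectors. The Riesz product and the recursion on Galois conjugates are not available, and we replace them by a commutator estimate.

The angular Fourier calculus behind that estimate is due to Guillemin and Kazhdan \cite{GK}; see \cite{PU} for a related commutator formula, and \cite{F97,FM} for flat surfaces. To the best of our knowledge, the idea of smoothing a billiard eigenfunction away from the vertices and using its angular modes to kill its transverse derivative belongs to the work \cite{OAI}, and we do not claim it. We use no result of \cite{OAI}. Our contributions are the quantitative estimate obtained by summing over scales and the lower bounds for right triangles.

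Section 2 sets up the flow and its twisted integrals. Section 3 contains the estimates on angular modes, and Section 4 sums them over scales. The uniform bounds are derived in Section 5. Section 6 treats right triangles.

\section{Background on polygonal billiards}

\subsection{Billiard flows}
A \textbf{polygon} $P$ is a compact connected planar region bounded by finitely many disjoint simple closed polygonal curves. Its interior angles are denoted by $\alpha_i$. The billiard flow $\phi_t$ preserves the normalized Lebesgue measure $\mu$ on $P\times\R/2\pi\Z$. For a function $f$ on this space, $\norm{f}_{\Lip}$ is $\norm{f}_\infty$ plus the Lipschitz constant. No compatibility with the reflections is required. We write $\norm{\cdot}$ for the $L^2$ norm, and $A\lesssim B$ if $A\le CB$ with $C$ depending only on $P$.

Gluing $P$ to its mirror image along the boundary gives a closed oriented flat surface $M$. The vertices form a finite set $\Sigma$ of cone points, with angles $2\alpha_i$. Let $\X$ be the unit tangent bundle of $M\setminus\Sigma$. The billiard is a factor of the geodesic flow on $\X$ with its normalized Liouville measure. We lift all functions to $\X$ and keep the notation $\phi_t,\mu$. In an oriented flat chart with fiber angle $\theta$, put
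\[
X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2 .
\]
These vector fields are globally defined, and $X$ generates $\phi_t$.

Let $\mathcal S$ be the space of functions $u$ on $\X$ that vanish over a neighborhood of $\Sigma$ and whose distributional derivatives $X^aY^bu$, $a,b\ge0$, all belong to $L^2$. Equivalently, all derivatives in $\partial_1,\partial_2$ are square integrable in charts. No regularity in $\theta$ is assumed. On $\mathcal S$ the operators $X$ and $Y$ commute and are skew-symmetric.

\subsection{The partial action of $\R^2$}
For $z\in\X$ and $\bs=(t,s)\in\R^2$, let $\phi_{\bs}z$ be the parallel transport of $z$, for unit time, along the geodesic with initial velocity $tz+sz^\perp$. It is defined if this segment avoids $\Sigma$. A rotation of the fibers conjugates $\phi_{\bs}$ to $\phi_{|\bs|}$. Hence $\phi_{\bs}$ is defined almost everywhere and preserves $\mu$. Its inverse is $\phi_{-\bs}$, and $\phi_{(t,0)}=\phi_t$.

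\begin{lemma}\label{lem:rect}
Let $Q\subset\R^2$ be a closed rectangle centered at the origin, and let $G_Q$ be the set of $z$ such that $\phi_{\bs}z$ is defined for all $\bs\in Q$. Then $\mu(\X\setminus G_Q)\lesssim\operatorname{area}(Q)$. For $z\in G_Q$, the map $\bs\mapsto\phi_{\bs}z$ is smooth on $Q$, with partial derivatives $X$ and $Y$.
\end{lemma}

\begin{proof}
If $z\notin G_Q$, a geodesic segment joins its base point to a cone point, and the vector of this segment in the frame $(z,z^\perp)$ lies in $Q$. Let $(\ell,\beta')$ be the polar coordinates of this vector, and let $\beta\in\R/2\alpha_i\Z$ be the direction of the segment at the cone point. These parameters determine $z$, and they pull $\mu$ back to a constant multiple of $\ell\,d\ell\,d\beta\,d\beta'$. Integrating gives the first claim. The second holds because the exponential map of a flat surface is a local isometry on its domain.
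\end{proof}

\subsection{Spectral theory}
The \textbf{spectral measure} $\sigma_f$ of $f\in L^2$ is the positive measure on $\R$ defined by
\[
\langle f\circ\phi_t,f\rangle=\int e^{i\lambda t}\,d\sigma_f(\lambda).
\]
By the spectral theorem, for every $g\in L^2$ there is a function $b$ such that
\begin{equation}\label{eq:spectral}
\langle f\circ\phi_t,g\rangle=\int e^{i\lambda t}b(\lambda)\,d\sigma_f(\lambda),\qquad \norm{b}_{L^2(\sigma_f)}\le\norm{g}.
\end{equation}
We write $I^\omega_r=[\omega-r,\omega+r]$.

\subsection{Twisted Birkhoff integrals}
Fix a smooth even probability density $\rho$, compactly supported in $(-1,1)$, whose Fourier transform $\widehat\rho(\xi)=\int e^{i\xi t}\rho(t)\,dt$ is nonnegative. A convolution square will do. Note that $\widehat\rho\ge\cos1>1/2$ on $[-1,1]$.

\begin{definition}
Let $\omega\in\R$, $0<\delta\le1$, and let $l\geq1$ be an integer. Put
\[
Q_l=[-2^l,2^l]\times[-\delta2^{-l},\delta2^{-l}],\qquad
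k_l(t,s)=\delta^{-1}e^{-i\omega t}\rho(2^{-l}t)\,\rho(2^ls/\delta).
\]
The \textbf{twisted Birkhoff integral} of $f$ at scale $l$ is
\[
S_l=\int_{Q_l}k_l(\bs)\,(\mathbf 1_{G_{Q_l}}f)\circ\phi_{\bs}\,d\bs .
\]
\end{definition}

All the rectangles $Q_l$ have area $4\delta$. We write $D=X-i\omega$, which is also skew-symmetric on $\mathcal S$.

\begin{lemma}\label{lem:deriv}
If $\norm{f}_\infty\le1$, then $S_l\in\mathcal S$, $\norm{S_l}\le1$, and
\[
\norm{D^aY^bS_l}\lesssim2^{-al}(2^l/\delta)^b\qquad(0\le a\le1,\ 0\le b\le2).
\]
\end{lemma}

\begin{proof}
Let $F=\mathbf 1_{G_{Q_l}}f$. For $k$ smooth and supported in the interior of $Q_l$, put $S[k]=\int k(\bs)F\circ\phi_{\bs}\,d\bs$, so that $\norm{S[k]}\le\norm{k}_1$. For a test function $\Psi$ on $\X$,
\[
\langle S[k],\Psi\rangle=\int k(\bs)\langle F,\Psi\circ\phi_{-\bs}\rangle\,d\bs .
\]
On $G_{Q_l}$ we have $(X\Psi)\circ\phi_{-\bs}=-\partial_t(\Psi\circ\phi_{-\bs})$ by Lemma \ref{lem:rect}, and similarly for $Y$. Integration by parts gives $XS[k]=-S[\partial_tk]$ and $YS[k]=-S[\partial_sk]$. Thus all derivatives lie in $L^2$, and the bounds follow from the formula for $k_l$.

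Finally, if $z\in G_{Q_l}$ and $\bs\in\operatorname{supp}k_l$, the base point of $\phi_{-\bs}z$ is at distance at least $\operatorname{dist}(\operatorname{supp}k_l,\partial Q_l)$ from $\Sigma$. So $S_l$ vanishes near $\Sigma$.
\end{proof}

\subsection{Relation between $\sigma_f$ and $S_l$}

\begin{lemma}\label{lem:relation}
If $\norm{f}_{\Lip}\le1$ and $r\le2^{-l}$, then $\sigma_f(I_r^\omega)\le2\operatorname{Re}\langle S_l,f\rangle+C\delta$, where $C$ depends only on $P$.
\end{lemma}

\begin{proof}
The points within distance $|s|\le1$ of a side have measure $O(|s|)$. Therefore $\norm{f\circ\phi_{(0,-s)}-f}_1\lesssim|s|$. On $G_{Q_l}$ we have $\phi_{-\bs}=\phi_{(0,-s)}\circ\phi_{-t}$ for $\bs\in Q_l$. Together with Lemma \ref{lem:rect}, this gives
\[
\langle\mathbf 1_{G_{Q_l}}f,f\circ\phi_{-\bs}\rangle=\langle f\circ\phi_t,f\rangle+O(\delta).
\]
Integrating against $k_l$, we obtain
\[
\langle S_l,f\rangle=\int\widehat\rho\big(2^l(\lambda-\omega)\big)\,d\sigma_f(\lambda)+O(\delta).
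\]
The integrand is nonnegative, and at least $1/2$ on $I^\omega_r$.
\end{proof}

\section{Preliminary results}

\subsection{Angular modes}
Let $\Pi_j$ be the orthogonal projection onto the functions that are multiples of $e^{ij\theta}$ on each fiber. A bounded real sequence $h=(h_j)$ defines a self-adjoint operator $h=\sum h_j\Pi_j$. It commutes with $\partial_1,\partial_2$ in charts, so it preserves $\mathcal S$. The operators
\[
\eta_\pm=\tfrac12(X\mp iY)=\tfrac12e^{\pm i\theta}(\partial_1\mp i\partial_2)
\]
shift the modes by $\pm1$. Consequently
\begin{equation}\label{eq:modes}
\Pi_jXu=\eta_+\Pi_{j-1}u+\eta_-\Pi_{j+1}u,\qquad
-i\Pi_jYu=\eta_+\Pi_{j-1}u-\eta_-\Pi_{j+1}u .
\end{equation}
We write $\norm{\nabla u}^2=\norm{Xu}^2+\norm{Yu}^2$.

\begin{lemma}\label{lem:energy}
Let $u\in\mathcal S$ and $e_j=\frac14\norm{\nabla\Pi_ju}^2$. Then
\begin{align}
|e_{j-1}-e_{j+1}|&\le\norm{\Pi_jXu}\,\norm{\Pi_jYu},\label{eq:diff}\\
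2(e_{j-1}+e_{j+1})&=\norm{\Pi_jXu}^2+\norm{\Pi_jYu}^2,\label{eq:sum}\\
\norm{\nabla\Pi_0u}^2&\le4\norm{Xu}\,\norm{Yu}.\label{eq:pestov}
\end{align}
The same holds on any oriented flat surface, for $u$ supported over a compact set without cone points.
\end{lemma}

\begin{proof}
For $v\in\mathcal S$, two integrations by parts give $\langle Xv,Yv\rangle=\langle Yv,Xv\rangle$. Hence $\norm{\eta_\pm v}^2=\frac14\norm{\nabla v}^2$. Now \eqref{eq:diff} and \eqref{eq:sum} follow from \eqref{eq:modes}, the identity $\norm{a}^2-\norm{b}^2=\operatorname{Re}\langle a+b,a-b\rangle$, and the parallelogram law. By \eqref{eq:sum}, $e_j\to0$. Summing \eqref{eq:diff} over odd $j>0$ gives \eqref{eq:pestov}.
\end{proof}

\subsection{Bound for the transverse derivative}
Fix an integer $J\ge1$, and set
\[
c_j=\max\Big(0,1-\frac{|j|}{4J}\Big),\qquad p_j=\frac{c_j^2+c_{j+1}^2}2,\qquad B(u,v)=\langle pYu,Yv\rangle .
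\]
The form $B$ is Hermitian and nonnegative, and $p_j\ge1/32$ for $|j|\le3J$. The useful feature of the next bound is that $Yu$ does not appear on its right side.

\begin{lemma}\label{lem:comm}
For $u,v\in\mathcal S$,
\[
|B(u,v)|\le9J\big(\norm{Du}\,\norm{Yv}+\norm{u}\,\norm{DYv}\big)+\frac{|\omega|}J\,\norm{u}\,B(v,v)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $h_j=\sum_{n\le j}c_n^2$ and $q_j=(c_j^2-c_{j+1}^2)/2$. Then $0\le h_j\le8J$ and $|q_j|\le\sqrt{p_j}/(4J)$. By \eqref{eq:modes},
\[
\Pi_j(hX-Xh)u=c_j^2\,\eta_+\Pi_{j-1}u-c_{j+1}^2\,\eta_-\Pi_{j+1}u=-ip_j\Pi_jYu+q_j\Pi_jXu .
\]
In other words, $hDu-Dhu=-ipYu+qDu+i\omega qu$. Pairing with $Yv$ gives
\[
-iB(u,v)=\langle(h-q)Du,Yv\rangle+\langle hu,DYv\rangle-i\omega\langle u,qYv\rangle .
\]
It remains to apply the Cauchy--Schwarz inequality to each term.
\end{proof}

\subsection{Arithmetic of the angles}
A loop around the $i$th vertex multiplies the $j$th mode by $e^{\pm2\sqrt{-1}j\alpha_i}$. With $\norm{\cdot}_{\R/\Z}$ denoting the distance to $\Z$, we measure these phases by
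\[
\kappa_j=\max_i\norm{j\alpha_i/\pi}_{\R/\Z}\quad(j\ne0),\qquad\kappa_0=1 .
\]

\begin{lemma}\label{lem:poincare}
For $u\in\mathcal S$ and $j\in\Z$ we have $\kappa_j\norm{\Pi_j(u-\int u\,d\mu)}\lesssim\norm{\nabla\Pi_ju}$.
\end{lemma}

\begin{proof}
The surface $M$ is bi-Lipschitz to a smooth closed connected surface, so it satisfies the Poincar\'e inequality. This is the case $j=0$.

Let $j\neq0$ and $v=\Pi_ju$. Choose a vertex whose angle $\alpha$ realizes $\kappa_j$, and a fixed round annulus $\mathcal A$ about it. Along each circle of $\mathcal A$, in a parallel frame, $v$ is a function of the polar angle with $v(\beta+2\alpha)=e^{\pm2ij\alpha}v(\beta)$. Its frequencies lie in $\pm j+(\pi/\alpha)\Z$, so they have modulus at least $\pi\kappa_j/\alpha$. Hence $\kappa_j\norm{v}_{L^2(\mathcal A)}\lesssim\norm{\nabla v}$. Now $|v|$ is a function on $M$ whose gradient has norm at most $\norm{\nabla v}$. The Poincar\'e inequality gives $\norm{v}\lesssim\norm{\nabla v}+\norm{v}_{L^2(\mathcal A)}$, and the claim follows.
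\end{proof}

\begin{definition}\label{def:dioph}
The polygon $P$ is \textbf{Diophantine}, with exponent $\tau\ge1$, if there is $c>0$ such that $\kappa_j\ge cj^{-\tau}$ for all $j\ge1$.
\end{definition}

One Diophantine number among the $\alpha_i/\pi$ suffices. Thus almost every polygon is Diophantine with every exponent $\tau>1$. Explicit examples come from the following consequence of the theory of linear forms in logarithms.

\begin{theorem}[see \cite{Ba}, Theorem 3.1]
If $\zeta$ is an algebraic number of modulus one and is not a root of unity, there are $c,\tau>0$ such that $|\zeta^j-1|\ge cj^{-\tau}$ for all $j\ge1$.
\end{theorem}

If the vertices of $P$ have algebraic coordinates, then $e^{2i\alpha}$ is algebraic for each angle $\alpha$. Such a polygon is therefore either rational or Diophantine. The triangle with sides $3,4,5$ is an example of the second kind.

\section{Modulus of continuity for arbitrary polygons}

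The next proposition requires no assumption on the angles. Put $\kappa_j(\omega)=\max(\kappa_j,\min(1,|\omega|))$.

\begin{prop}\label{prop:modulus}
Let $f$ have zero mean and $\norm{f}_{\Lip}\le1$. Let $\omega\in\R$, $0<r\le1/10$ and $0\le K\le\log(1/r)^{1/7}$. If $\kappa_j(\omega)>0$ for $|j|\le K$, then
\[
\sigma_f(I^\omega_r)\lesssim\log(1/r)^{-1/14}\Big(1+\sum_{|j|\le K}\frac{\norm{\Pi_jf}}{\kappa_j(\omega)}\Big)+\Big(\sum_{|j|>K}\norm{\Pi_jf}^2\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
Choose
\[
L=\lfloor\log_2(1/r)\rfloor\ge\log(1/r),\qquad J=\lceil L^{1/7}\rceil,\qquad\delta=J^{-1/2},
\]
and write $\Lambda=1+|\omega|$. Let $U_0=0$, $U_k=S_1+\dots+S_k$ and $U=U_L/L$. By Lemmas \ref{lem:deriv} and \ref{lem:relation},
\begin{equation}\label{eq:U}
\norm{U}\le1,\qquad\norm{DU}\lesssim1/L,\qquad\sigma_f(I^\omega_r)\lesssim|\langle U,f\rangle|+\delta .
\end{equation}

\textbf{Step 1: orthogonality between scales.} For $l\le k$, Lemma \ref{lem:deriv} gives
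\[
|\langle DYS_k,DYS_l\rangle|=|\langle DS_k,DY^2S_l\rangle|\lesssim\delta^{-2}2^{l-k}.
\]
Summing over pairs of scales, we get $\norm{DYU_k}\lesssim\sqrt L/\delta$ for all $k\le L$. The same lemma gives $\norm{YU_k}\lesssim2^k/\delta$.

\textbf{Step 2: the transverse derivative of $U$.} Let $a_k=B(U_k,U_k)^{1/2}$. Lemma \ref{lem:comm}, with $u=S_k$ and $v=U_k+U_{k-1}$, yields
\[
a_k^2-a_{k-1}^2=\operatorname{Re}B(S_k,U_k+U_{k-1})\le\frac{CJ\sqrt L}{\delta}+\frac{|\omega|}J(a_k+a_{k-1}).
\]
After summation, $a=\max_{k\le L}a_k$ satisfies $a^2\le CJL^{3/2}/\delta+2L|\omega|a/J$. Therefore
\begin{equation}\label{eq:YU}
\Big(\sum_{|j|\le3J}\norm{\Pi_jYU}^2\Big)^{1/2}\lesssim\frac aL\lesssim\Big(\frac J{\delta\sqrt L}\Big)^{1/2}+\frac{|\omega|}J\lesssim\frac\Lambda J .
\end{equation}

\textbf{Step 3: the gradient of each mode.} Let $e_j=\frac14\norm{\nabla\Pi_jU}^2$. By \eqref{eq:U}, $\norm{XU}\lesssim\Lambda$. So \eqref{eq:diff}, \eqref{eq:sum} and \eqref{eq:YU} imply
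\[
\sum_{|j|\le3J}|e_{j-1}-e_{j+1}|\lesssim\frac{\Lambda^2}J,\qquad\sum_{|j|\le3J}e_j\lesssim\Lambda^2 .
\]
By the second bound, each parity class contains an index $|j|\le3J$ with $e_j\lesssim\Lambda^2/J$. The first bound extends this to the whole class. Thus
\begin{equation}\label{eq:grad}
\norm{\nabla\Pi_jU}\lesssim\Lambda\delta\qquad(|j|\le3J).
\end{equation}
Since $i\omega U=XU-DU$, equations \eqref{eq:sum} and \eqref{eq:U} then give
\begin{equation}\label{eq:omega}
|\omega|\,\norm{\Pi_jU}\lesssim\Lambda\delta\qquad(|j|\le J).
\end{equation}

\textbf{Step 4: the ranges of $\omega$.} Let $|j|\le K$, and note that $K\le J$. If $|\omega|\ge1$, then \eqref{eq:omega} gives $\norm{\Pi_jU}\lesssim\delta$. If $|\omega|\le1$, then $\Lambda\le2$, and we may use either \eqref{eq:omega}, or \eqref{eq:grad} with Lemma \ref{lem:poincare}. As $f$ has zero mean, in all cases
\[
|\langle\Pi_jU,\Pi_jf\rangle|\lesssim\delta\,\norm{\Pi_jf}/\kappa_j(\omega).
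\]
For the modes $|j|>K$ we use only $\norm{U}\le1$. The proposition follows from \eqref{eq:U}, because $\delta\le\log(1/r)^{-1/14}$.
\end{proof}

\section{Uniform bounds: irrational case}

\begin{theorem}\label{thm:main}
Let $f$ be a Lipschitz function with zero mean. Assume one of the following.
\begin{enumerate}
\item $P$ is Diophantine with exponent $\tau$, and $\gamma=1/(14\tau+7)$.
\item $P$ is irrational, $f$ is a trigonometric polynomial of degree at most $K_0$ in the direction (with coefficients depending on the position), and $\gamma=1/14$.
\end{enumerate}
Then there is $C$, depending only on $P$ and on $\tau$ or $K_0$, such that
\[
\sigma_f(I^\omega_r)\le C\norm{f}_{\Lip}^2\log(1/r)^{-\gamma}\qquad\text{for all }\omega\in\R,\ 0<r\le1/2 .
\]
\end{theorem}

\begin{proof}
We may assume that $\norm{f}_{\Lip}=1$ and that $r$ is small, since $\sigma_f(\R)\le1$. In case (2) all the $\kappa_j$ are positive, and we apply Proposition \ref{prop:modulus} with $K=K_0$.

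In case (1) we use $\sum_jj^2\norm{\Pi_jf}^2=\norm{\partial_\theta f}^2\le1$. For $K\geq1$ it gives
\[
\sum_{|j|\le K}\frac{\norm{\Pi_jf}}{\kappa_j}\le CK^{\tau-1/2},\qquad\sum_{|j|>K}\norm{\Pi_jf}^2\le K^{-2}.
\]
Take $K=\log(1/r)^\gamma$. Both terms in Proposition \ref{prop:modulus} are then $O(\log(1/r)^{-\gamma})$.
\end{proof}

The passage to correlations is the classical argument of Strichartz and Last \cite{La}.

\begin{theorem}\label{thm:corr}
Under the hypotheses of Theorem \ref{thm:main}, for all $g\in L^2$ and $T\ge2$,
\begin{gather*}
\frac1T\int_0^T|\langle f\circ\phi_t,g\rangle|^2dt\le C\norm{f}^2_{\Lip}\norm{g}^2(\log T)^{-\gamma},\\
\sup_{\omega\in\R}\Big\lVert\frac1T\int_0^Te^{-i\omega t}f\circ\phi_t\,dt\Big\rVert^2\le C\norm{f}^2_{\Lip}(\log T)^{-\gamma}.
\end{gather*}
\end{theorem}

\begin{proof}
Let $b$ be as in \eqref{eq:spectral}. By Fourier inversion, the first average is at most
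\[
\frac2T\int_\R\widehat\rho(t/T)|\langle f\circ\phi_t,g\rangle|^2dt
=4\pi\iint\rho\big(T(\lambda-\lambda')\big)b(\lambda)\overline{b(\lambda')}\,d\sigma_f(\lambda)\,d\sigma_f(\lambda').
\]
Since $2|b(\lambda)b(\lambda')|\le|b(\lambda)|^2+|b(\lambda')|^2$, this is at most
\[
4\pi\norm{\rho}_\infty\norm{g}^2\sup_\omega\sigma_f(I^\omega_{1/T}),
\]
and Theorem \ref{thm:main} applies. The second inequality follows from the first by pairing with unit vectors $g$ and applying Cauchy--Schwarz in $t$.
\end{proof}

\section{Right triangle case}

Now let $P$ be any right triangle, rational or not. Place its legs parallel to the axes and its hypotenuse in the direction $\alpha\in(0,\pi/2)$. Modulo $\pi$, a collision with a leg replaces the direction $\theta$ by $-\theta$, and a collision with the hypotenuse replaces it by $2\alpha-\theta$. Number the collisions of an orbit $n=1,2,\dots$, and let $m_t$ be the sum of $(-1)^n$ over the collisions with the hypotenuse up to time $t$. By induction on $n$,
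\begin{equation}\label{eq:direction}
\theta(t)\equiv\pm\big(\theta(0)+2\alpha m_t\big)\pmod\pi .
\end{equation}

\begin{theorem}\label{thm:slow}
For all $T\ge2$, $0\le t\le T$ and $K\ge1$,
\[
\mu\{|m_t|\ge K\log T\}\lesssim K^{-1/2}.
\]
\end{theorem}

The proof constructs an almost invariant function on a cover of $M$. It uses \eqref{eq:pestov} twice: first in dual form to obtain the function, and then to locate it.

\subsection{A planar cover}
Let $\widetilde M$ be the universal cover of the sphere $M$ with its two acute vertices removed. It is simply connected, and all its cone points have angle $\pi$. So its linear holonomy is $\pm\mathrm{Id}$. Every unit tangent vector therefore has a well-defined direction $\vartheta\in\R/\pi\Z$, and the flow preserves it. We normalize $d\vartheta$ to have total mass one.

Choose a locally bi-Lipschitz homeomorphism $w=x+iy:\widetilde M\to\C$ that conjugates a generator of the deck group to $w\mapsto w+i$. We require it to be a logarithmic polar coordinate near the two removed vertices. This means that on $\{\pm x\ge1\}$ a flat coordinate centered at the vertex is
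\[
\zeta=\text{const}\cdot e^{a_\pm w},\qquad a_-=2\alpha,\quad a_+=2\alpha-\pi .
\]
Such a map exists because the rest of $M$ is a compact annulus. It has the following properties.
\begin{itemize}
\item The Dirichlet integral on $\widetilde M$ is comparable to the Euclidean one in $w$.
\item The area element satisfies $dA\lesssim e^{-c|x|}dx\,dy$ for some $c>0$.
\item For every lifted orbit, $|m_t|\le|y(\phi_tz)-y(z)|+O(1)$.
\end{itemize}
For the last property, note that the lifts of the hypotenuse cut $\widetilde M$ into sheets indexed by $\Z$, and that $y$ differs from the index of the sheet by a bounded amount. Each collision exchanges the two copies of $P$ in $M$, so $\pm m_t$ is the change of index.

Let $\mathcal H$ be the Hilbert space of real functions on $\widetilde M$ with finite Dirichlet integral, modulo constants. Through $w$ it is the homogeneous Sobolev space of the plane. Hence smooth compactly supported functions vanishing near the cone points are dense in it.

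Fix $T\ge2$. For each $\vartheta$, define the \textbf{stretched metric} by dividing lengths in the direction $\vartheta$ by $T$ and multiplying perpendicular lengths by $T$. Let $\norm{\cdot}_\vartheta$ be its $L^2$ norm on $1$-forms and $*_\vartheta$ its Hodge star. A family $u=(u_\vartheta)\in L^2(d\vartheta;\mathcal H)$ may be viewed as a function on the unit tangent bundle. We set
\[
\E(u)=\int\norm{du_\vartheta}_\vartheta^2\,d\vartheta=T^2\norm{Xu}^2+T^{-2}\norm{Yu}^2,\qquad\bar u=\int u_\vartheta\,d\vartheta .
\]
Inequality \eqref{eq:pestov} extends to such families by density, and gives
\begin{equation}\label{eq:mean}
\int_\C|\nabla\bar u|^2\,dx\,dy\lesssim\E(u).
\end{equation}
Here and below, implicit constants do not depend on $T$.

\subsection{Local estimates near the vertices}
On $\{\pm x\ge1\}$ the stretched metric is the pullback of the Euclidean metric by $\mathcal L_\vartheta\zeta$, where $\mathcal L_\vartheta$ is a symmetric real linear map with eigenvalues $T^{-1}$ and $T$. Since $\mathcal L_\vartheta\zeta/\zeta$ has positive real part, we can define
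\[
w_\vartheta=x_\vartheta+iy_\vartheta=w+a_\pm^{-1}\operatorname{Log}(\mathcal L_\vartheta\zeta/\zeta).
\]
This is the lift of $\mathcal L_\vartheta$ through the exponential map. It is an oriented conformal coordinate for the stretched metric. The difference $w_\vartheta-w$ depends only on $y$, and
\[
|w_\vartheta-w|\le H-2,\qquad H=C_1\log T,
\]
for a suitable $C_1=C_1(P)$. Let $E^\vartheta_\pm$ be the part of $\{\pm x\ge1\}$ where $\pm x_\vartheta\ge H$. It lies in $\{\pm x\ge2\}$, and $w_\vartheta$ maps it onto a half-plane.

For a function $v$ on $\widetilde M$ we consider two kinds of radial averages. Let $A_\pm v(y)$ be the mean of $v$ over the segment $2H\le\pm x\le3H$ at height $y$. Let $A^\vartheta_\pm v(y)$ be the same mean taken in the coordinate $w_\vartheta$.

\begin{lemma}\label{lem:ends}
For $v\in\mathcal H$, $x\in\R$ and $u\in L^2(d\vartheta;\mathcal H)$,
\begin{align}
\norm{A_\pm v-A^\vartheta_\pm v}^2_{L^2(dy)}&\lesssim H\norm{dv}_\vartheta^2,\label{eq:e1}\\
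\norm{v(x+i\,\cdot)-A_\pm v}^2_{L^2(dy)}&\lesssim(|x|+H)\int_\C|\nabla v|^2,\label{eq:e2}\\
\Big\lVert\int(A^\vartheta_+u_\vartheta-A^\vartheta_-u_\vartheta)\,d\vartheta\Big\rVert^2_{L^2(dy)}&\lesssim H\,\E(u).\label{eq:e3}
\end{align}
\end{lemma}

\begin{proof}
In the coordinate $w_\vartheta$, both $A_\pm v(y)$ and $A^\vartheta_\pm v(y)$ are means over horizontal segments of length $H$ in the box
\[
H\le\pm x_\vartheta\le4H,\qquad|y_\vartheta-y|\le H .
\]
By the trace and Poincar\'e inequalities and scaling, the square of their difference is at most an absolute constant times the Dirichlet integral of $v$ over this box. Integrating in $y$ and using conformal invariance gives \eqref{eq:e1}.

Inequality \eqref{eq:e2} is Cauchy--Schwarz on horizontal lines. Together with \eqref{eq:mean}, it gives $\norm{A_+\bar u-A_-\bar u}_{L^2(dy)}^2\lesssim H\E(u)$. Combining this with \eqref{eq:e1} proves \eqref{eq:e3}.
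\end{proof}

\subsection{An almost invariant function}
Fix a smooth $\psi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$.

\begin{prop}\label{prop:almost}
For every $R\ge3H$ there is a family $G=(G_\vartheta)$ of functions $\widetilde M\to[0,1]$ such that
\[
\E(G)\lesssim1,\qquad\int_{|y|\le7R}|\bar G-\psi(y/R)|^2\,dA\lesssim H .
\]
\end{prop}

\begin{proof}
On $\{|x|\ge2\}$ put $\Psi_\vartheta=\psi(x_\vartheta/R)\psi(y_\vartheta/R)$. Extend it to a compactly supported Lipschitz function on $\widetilde M$ by the same formula, using $w$ on $\{|x|\le1\}$ and a linear interpolation between $w$ and $w_\vartheta$ in between. Its stretched energy on $E^\vartheta_\pm$ is $O(1)$, but it may be very large elsewhere. We will correct it there.

Let $\chi_\vartheta$ equal $1$ outside $E^\vartheta_+\cup E^\vartheta_-$. On these two sets, let it equal $1$ for $|x_\vartheta|\le2H$, vanish for $|x_\vartheta|\ge3H$, and be affine in $x_\vartheta$ in between. Consider the forms $\nu_\vartheta=\chi_\vartheta\,d\Psi_\vartheta$. In the Hilbert space of families of $1$-forms with squared norm $\int\norm{\cdot}_\vartheta^2\,d\vartheta$, write
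\[
\nu=dv+\beta,\qquad v\in L^2(d\vartheta;\mathcal H),\quad\beta\perp dL^2(d\vartheta;\mathcal H).
\]
For almost every $\vartheta$, the form $*_\vartheta\beta_\vartheta$ is closed on $\widetilde M$ in the sense of distributions. As $\widetilde M$ is simply connected, $*_\vartheta\beta_\vartheta=du_\vartheta$ for a family $u$ with $\E(u)=\norm{\beta}^2$.

On the support of $d\chi_\vartheta$ we have $\Psi_\vartheta=\psi(y_\vartheta/R)$. Since $d\nu_\vartheta=d\chi_\vartheta\wedge d\Psi_\vartheta$, Stokes' formula and \eqref{eq:e3} give
\begin{align*}
\norm{\beta}^2=\iint_{\widetilde M}\nu_\vartheta\wedge du_\vartheta\,d\vartheta
&=\Big|\int_\R\frac{\psi'(y/R)}R\int(A^\vartheta_+u_\vartheta-A^\vartheta_-u_\vartheta)(y)\,d\vartheta\,dy\Big|\\
&\lesssim(H/R)^{1/2}\norm{\beta}.
\end{align*}
Hence $\norm{\beta}^2\lesssim H/R$.

Put $F=\Psi-v$. Then $dF=(1-\chi)d\Psi+\beta$, and the first term is supported in $E_+^\vartheta\cup E_-^\vartheta$. So $\E(F)\lesssim1$.

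On $E^\vartheta_-$ the form $\nu_\vartheta$ has size $O(1/R)$ in the coordinate $w_\vartheta$, and its support has area $O(HR)$. Thus the stretched energy of $v_\vartheta$ on $E_-^\vartheta$, integrated in $\vartheta$, is $O(H/R)$. Fix the additive constant in $v_\vartheta$ by requiring mean zero on the square
\[
-H-14R\le x_\vartheta\le-H,\qquad|y_\vartheta|\le7R .
\]
On each vertical segment of this square, the integral of $v_\vartheta^2$ is at most $O(R)$ times the Dirichlet integral over the square, by the trace and Poincar\'e inequalities. With $I=[-7R,7R]$, we obtain
\begin{equation}\label{eq:trace}
\int\big\lVert A^\vartheta_-|v_\vartheta|\big\rVert^2_{L^2(I)}\,d\vartheta\lesssim H .
\end{equation}

Define $G=\min(1,\max(0,F))$, so that $\E(G)\le\E(F)\lesssim1$. For $2H\le-x_\vartheta\le3H$ we have $|G_\vartheta-\psi(y_\vartheta/R)|\le|v_\vartheta|$. Therefore \eqref{eq:trace} and \eqref{eq:e1} yield
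\[
\norm{A_-\bar G-\psi(\cdot/R)}_{L^2(I)}^2\lesssim H .
\]
By \eqref{eq:e2} and \eqref{eq:mean}, it follows that $\norm{\bar G(x+i\,\cdot)-\psi(\cdot/R)}_{L^2(I)}^2\lesssim|x|+H$ for all $x$. Integration against $e^{-c|x|}dx$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}]
The displacement $\Delta(z)=|y(\phi_tz)-y(z)|$ is invariant under deck transformations, so it is a function on $\X$. Let $R\ge3H$ be an integer, and let $\Omega$ be the set of unit vectors over $\widetilde M$ with $|y|\le R$ and $3R\le\Delta\le6R$. Its measure is a fixed multiple of $R\,\mu\{3R\le\Delta\le6R\}$. Moreover $\phi_t\Omega$ lies over $\{2R\le|y|\le7R\}$.

Let $G$ be given by Proposition \ref{prop:almost}, and integrate over $\Omega$ the inequality
\[
1\le(1-G)+|G-G\circ\phi_t|+G\circ\phi_t .
\]
Since $0\le G\le1$, the first and last terms contribute at most
\[
\int_{|y|\le R}(1-\bar G)\,dA+\int_{2R\le|y|\le7R}\bar G\,dA\lesssim\sqrt{RH}.
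\]
The middle term contributes $O(\sqrt R)$, because $\norm{G-G\circ\phi_t}\le T\norm{XG}\lesssim1$. Thus $\mu\{3R\le\Delta\le6R\}\lesssim\sqrt{H/R}$. Summing over the scales $2^kR$, $k\geq0$, gives $\mu\{\Delta\ge3R\}\lesssim\sqrt{H/R}$.

As $|m_t|\le\Delta+O(1)$, the theorem follows for large $K$ by taking $R=\lfloor\frac14K\log T\rfloor$. For bounded $K$ it is trivial.
\end{proof}

\subsection{Lower bounds for the rate}
Define
\[
W(T)=\sup\Big\{\frac1T\int_0^T|\langle f\circ\phi_t,g\rangle|^2dt\ :\ \norm{f}_{\Lip}\le1,\ \int f\,d\mu=0,\ \norm{g}\le1\Big\}.
\]

\begin{theorem}\label{thm:sharp}
Let $P$ be a right triangle.
\begin{enumerate}
\item There is $c>0$ such that $W(T)\ge c(\log T)^{-2}$ for all $T\ge2$.
\item One has $W(T)=O((\log T)^{-\gamma})$ for some $\gamma>0$ if and only if $P$ is Diophantine.
\end{enumerate}
\end{theorem}

\begin{proof}
For $n\geq1$ let $f_n=\cos(2n\theta)$ and $\varepsilon_n=\norm{2n\alpha/\pi}_{\R/\Z}$. Then $f_n$ has zero mean, $\norm{f_n}^2=1/2$ and $\norm{f_n}_{\Lip}\lesssim n$. By \eqref{eq:direction},
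\[
|f_n\circ\phi_t-f_n|\le\min(2,\,2\pi\varepsilon_n|m_t|).
\]
Theorem \ref{thm:slow} therefore provides $c_0\in(0,\log2)$ with the following property: if $\varepsilon_n\log T\le c_0$, then $\norm{f_n\circ\phi_t-f_n}_1\le1/4$ for all $0\le t\le T$. In that case $\langle f_n\circ\phi_t,f_n\rangle\ge1/4$ on $[0,T]$. Hence
\begin{equation}\label{eq:lower}
\varepsilon_n\log T\le c_0\quad\Longrightarrow\quad W(T)\gtrsim n^{-2}.
\end{equation}
By Dirichlet's theorem, the hypothesis of \eqref{eq:lower} holds for some $n\le c_0^{-1}\log T$. This proves (1).

If $P$ is Diophantine, the bound in (2) is Theorem \ref{thm:corr}. Conversely, suppose that $W(T)\le C(\log T)^{-\gamma}$. Then \eqref{eq:lower} excludes $\varepsilon_n=0$. When $0<\varepsilon_n\le c_0$, apply it with $\log T=c_0/\varepsilon_n$ to get $n^{-2}\le C'\varepsilon_n^\gamma$. Since $\varepsilon_n\le2\kappa_n$, the triangle is Diophantine with exponent $\max(1,2/\gamma)$.
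\end{proof}

\begin{thebibliography}{99}
\bibitem{ACF} F. Arana-Herrera, J. Chaika and G. Forni, \emph{Weak mixing in rational billiards}, arXiv:2410.11117.
\bibitem{AF} J. Athreya and G. Forni, \emph{Deviation of ergodic averages for rational polygonal billiards}, Duke Math. J. 144 (2008).
\bibitem{Ba} A. Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.
\bibitem{BS14} A. Bufetov and B. Solomyak, \emph{On the modulus of continuity for spectral measures in substitution dynamics}, Adv. Math. 260 (2014).
\bibitem{BS21} A. Bufetov and B. Solomyak, \emph{H\"older regularity for the spectrum of translation flows}, J. \'Ec. polytech. Math. 8 (2021).
\bibitem{CP} G. Casati and T. Prosen, \emph{Mixing property of triangular billiards}, Phys. Rev. Lett. 83 (1999).
\bibitem{CF} J. Chaika and G. Forni, \emph{Weakly mixing polygonal billiards}, arXiv:2003.00890.
\bibitem{F97} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997).
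\bibitem{F22} G. Forni, \emph{Twisted translation flows and effective weak mixing}, J. Eur. Math. Soc. 24 (2022).
\bibitem{F23} G. Forni, \emph{Effective unique ergodicity and weak mixing of translation flows}, arXiv:2311.02714.
\bibitem{FM} G. Forni and N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, preprint, 2025.
\bibitem{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).
\bibitem{HZ} J. Huang and H. Zhao, \emph{Ultraslow diffusion and weak ergodicity breaking in right triangular billiards}, Phys. Rev. E 95 (2017).
\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).
\bibitem{La} Y. Last, \emph{Quantum dynamics and decompositions of singular continuous spectra}, J. Funct. Anal. 142 (1996).
\bibitem{MM} J. Marshall-Maldonado, \emph{Quantitative weak mixing of self-affine tilings}, arXiv preprint, 2024.
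\bibitem{OAI} OpenAI, \emph{Weak mixing of triangular billiards with an irrational angle}, preprint, October 2026, github.com/openai/math.
\bibitem{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005).
\bibitem{Vo} Ya. Vorobets, \emph{Ergodicity of billiards in polygons}, Sb. Math. 188 (1997).
\bibitem{WCP} J. Wang, G. Casati and T. Prosen, \emph{Nonergodicity and localization of invariant measure for two colliding masses}, Phys. Rev. E 89 (2014).
\end{thebibliography}

\end{document}
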